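\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\ab}{ab}
\DeclareMathOperator{\dil}{dil}
\newcommand{\step}[1]{\par\smallskip\noindent\texttt{#1}\par}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\begin{document}
\title[Differentiable structures that do not come from PI-spaces]{Differentiable structures that do not come from PI-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

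\begin{abstract}
For every $n\ge2$ we construct a differentiability space of analytic dimension $n$ such that every Lipschitz map into it from a subset of a PI-space has rank at most one. Thus, unlike in the earlier PI-unrectifiable examples, the Poincar\'e inequality cannot be recovered by enlarging the metric. The same holds for its blow-ups, whose length metrics are not even doubling. The space can be chosen to differentiate Lipschitz maps into any given superreflexive Banach space.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection*{Background}
A PI-space is a complete metric space with a doubling measure which supports a Poincar\'e inequality in the sense of \cite{HK}. Cheeger \cite{Ch} proved a version of Rademacher's Theorem for PI-spaces, and the spaces in which his conclusion holds are called differentiability spaces. They have been characterized by Keith's Lip-lip condition and by Alberti representations \cite{Ke,Ba,ScDer}. A basic problem is to decide whether they are really more general than PI-spaces.

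Cheeger, Kleiner and Schioppa \cite{CKS} asked whether every differentiability space is \emph{PI-rectifiable}, that is, a countable union of subsets of PI-spaces up to a null set. They suggested testing this on blow-ups. Schioppa \cite{ScBlow} proved that generic blow-ups of differentiability spaces are differentiability spaces, and that on suitable iterated blow-ups weak gradients behave as they do in PI-spaces. He also raised the possibility that the blow-ups might nevertheless never be PI-spaces. If Lipschitz maps into \emph{all} Banach spaces with the Radon--Nikodym property are differentiable, then the space is PI-rectifiable, by work of Bate and Li \cite{BL} and of Eriksson-Bique \cite{EB}. Without that hypothesis there are counterexamples. The first is due to Schioppa \cite{ScEx}, and Bate and Wald \cite{BW} found a whole family, using the shortcuts of Le Donne, Li and Rajala \cite{LLR}.

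In all these counterexamples the differentiable structure still comes from a Poincar\'e inequality. The spaces of \cite{BW} are Laakso spaces in which certain distances have been shortened, and it is observed in \cite{BW} that the space of \cite{ScEx} is a PI-space for its length metric. In each case the identity is a Lipschitz map from a PI-space onto the example, and it identifies the cotangent bundles. So these spaces are rectifiable by PI-spaces if, as in classical geometric measure theory, one allows Lipschitz parametrizations in place of biLipschitz ones. This leaves a weaker form of the question.
\begin{quote}
Is every differentiable structure induced, piece by piece, by Lipschitz maps defined on subsets of PI-spaces? If not, does this become true after blowing up?
\end{quote}

\subsection*{Results}
We show that both answers are negative.

\begin{defn}[Rank]
Let $Y$ be a differentiability space, $A\subset Y$ a Borel set, and $F$ a Lipschitz map from $A$ to a metric space $Z$. We say that $F$ has \textbf{rank at most one} if, for any two Lipschitz functions $f,g:Z\to\R$, the differentials $d(f\circ F)$ and $d(g\circ F)$ are linearly dependent at a.e.\ point of $A$.
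\end{defn}

\begin{thm}\label{thm:main}
Let $n\ge2$ and let $V$ be a superreflexive Banach space. There is a complete doubling metric measure space $(X,\mu)$, with $\mu(B(z,r))\approx r^s$ for some $s$ and all $r\le1$, which has the following properties.
\begin{description}
\item[(Diff)] $X$ is a differentiability space with a global chart $\varphi:X\to\R^n$, and every Lipschitz map $X\to V$ is differentiable $\mu$-a.e.
\item[(Rank)] Let $Y$ be a PI-space, or any complete quasiconvex differentiability space with a doubling measure. Every Lipschitz map from a Borel subset of $Y$ into $X$, or into any blow-up of $X$, has rank at most one.
\item[(Blow1)] At $\mu$-a.e.\ point, every blow-up of $(X,\mu)$ is a differentiability space of analytic dimension $n$.
\item[(Blow2)] In every blow-up of $X$, at every point, no rectifiable path component is doubling for its length metric. In particular, no blow-up carries a measure which makes it a PI-space.
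\end{description}
If $n\ge3$ and $V$ is a Hilbert space, one can take $s$ arbitrarily close to $n$.
\end{thm}

In particular, no set of positive measure in $X$ or in a generic blow-up arises from a subset of a PI-space by shrinking the metric and keeping the charts. The examples of \cite{ScEx,BW} cannot parametrize $X$ either: composing with the identity map described above shows that Lipschitz maps from them to $X$ have rank at most one.

The theorem is sharp in three respects. Rank one cannot be avoided, because every differentiability space of positive dimension contains curve fragments of positive length \cite{Ba}. (Accordingly, we make no claim about analytic dimension one.) The single target $V$ cannot be replaced by all spaces with the Radon--Nikodym property, by \cite{BL,EB}. Finally, $s=n$ would force $n$-rectifiability \cite{BLrect}.

The space $X$ is a tower of branched double covers of $\R^n$, or of a Carnot group. The $k$-th cover involves three lengths
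\[
\delta_k\ll t_k\ll R_k .
\]
Its two sheets typically lie at distance $t_k$. Over a net of spacing $t_k$ they are \emph{pinched} to distance $\delta_k$. They actually meet, and branch, only along a pattern of the much larger period $R_k$.

The branching gives \textbf{(Rank)}. The covers come in blocks of $m$ which share the same period $R$ but have different branch points. A quasiconvex space which maps to $X$ with rank two must contain $m+1$ points at mutual distances comparable to $R$. Since $m$ is arbitrary, it cannot be doubling. In $X$ itself the corresponding points are spread over the different scales $t_k$, so $X$ is doubling.

The pinching gives \textbf{(Diff)}. The obstacle to differentiability is a function which jumps from one sheet to the other while having small gradient. The pinches limit such a jump to size $\delta_k$, so it is visible only very near them. If the base has dimension $Q$, the visible set has density $(\delta_k/t_k)^Q$, whereas the jump costs $q$-energy of density at least about $(\delta_k/R_k)^q$. For $q<Q$ and $\delta_k$ small the cost dominates, \emph{however large $R_k/t_k$ is}.

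Several ingredients are borrowed. Branched double covers and their monodromy were used by Schioppa \cite{ScCur} to exclude Lipschitz surfaces. Gluing sheets along walls goes back to Laakso \cite{La}. The idea of pinching sheets, and of controlling the jumps by energy in dimension above two, is from \cite{ScEx}. Its extension to uniformly convex targets is from \cite{BW}. In those two papers the pinches are spaced like the places where the sheets meet. The new points here are that these two scales can be separated at will, and that this freedom lets one hide an infinite-dimensional length geometry inside a doubling differentiability space.

\subsection*{Organization}
Section~\ref{sec:back} lists the results that we quote. Section~\ref{sec:tower} constructs $X$. Section~\ref{sec:diff} proves \textbf{(Diff)}; the main estimate is Lemma~\ref{lem:jumps}. Section~\ref{sec:maps} contains the monodromy argument and completes the proof of Theorem~\ref{thm:main}.

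\subsection*{Notational conventions}
Balls are closed, $\N=\{1,2,\dots\}$, and $\ii=\sqrt{-1}$. We write $a\lesssim b$ if $a\le Cb$, where $C$ depends only on the data $G$, $\kappa$, $V$ fixed below and on any parameters shown as subscripts. We write $a\approx b$ if $a\lesssim b\lesssim a$.

\section{Background Material}\label{sec:back}

\subsection{Differentiability spaces and blow-ups}
Let $\psi:Y\to\R^N$ be Lipschitz. A map $f$ from $Y$ to a Banach space $V$ is \textbf{differentiable} at $y$ with respect to $\psi$ if there is a unique linear map $df(y):\R^N\to V$ such that
\[
f(y')=f(y)+df(y)\bigl(\psi(y')-\psi(y)\bigr)+o(d(y,y')).
\]
A pair $(U,\psi)$, with $U$ Borel, is a \textbf{chart} of dimension $N$ if every real-valued Lipschitz function is differentiable a.e.\ on $U$. A \textbf{differentiability space} is a metric measure space which is covered, up to a null set, by countably many charts. It has \textbf{analytic dimension} $N$ if they all have dimension $N$. The differential of a Lipschitz function defined on a subset $A$ is that of any Lipschitz extension. If the measure is doubling, it does not depend on the extension at density points of $A$.

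A \textbf{blow-up} of $Y$ at $y$ is a pointed Gromov--Hausdorff limit of rescalings $(\lambda_lY,y)$ with $\lambda_l\to\infty$. When measures are involved, we also require the normalized measures to converge. A space is \textbf{$C$-quasiconvex} if any two points $y,y'$ are joined by a curve of length at most $Cd(y,y')$. For complete doubling spaces this property passes to blow-ups.

\begin{thm}[Quoted results]\label{thm:quoted}
Let $Y$ be a complete metric space with a doubling measure.
\begin{description}
\item[(PI)] \cite{Ch}. If $Y$ is a PI-space, then it is a quasiconvex differentiability space.
\item[(Lines)] \cite[Introduction and Sec.~7]{CKS}. Let $Y$ be a differentiability space and $(U,\psi)$ a chart of dimension $N$. For a.e.\ $y\in U$ there is a norm $\|\cdot\|_y$ on $\R^N$ with the following property. If $(Y_\infty,\psi_\infty)$ is a blow-up of $(Y,\psi)$ at $y$ and $v\in\R^N$, then through every point of $Y_\infty$ there is a $\|v\|_y$-Lipschitz curve $\gamma:\R\to Y_\infty$ with $(\psi_\infty\circ\gamma)'\equiv v$.
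\item[(Stab)] \cite{ScBlow}. If $Y$ is a differentiability space, then at a.e.\ point all its measured blow-ups are differentiability spaces.
\end{description}
\end{thm}

In \cite{CKS}, \textbf{(Lines)} is stated as the existence of an Alberti representation of the limit measure on such curves. That measure has full support, so the curves pass through a dense set of points. By the Arzel\`a--Ascoli Theorem there is one through every point.

\subsection{Carnot groups}
Let $G$ be a Carnot group whose first layer has dimension $n\ge2$ and whose homogeneous dimension is $Q\ge3$. The reader may keep in mind $G=\R^n$ with $n\ge3$. Other groups are needed only for $n=2$ and for general targets.

Let $\partial_1,\dots,\partial_n$ be an orthonormal basis of left-invariant horizontal fields, $\nabla=(\partial_1,\dots,\partial_n)$, and $d_G$ the Carnot--Carath\'eodory distance. Denote the dilations by $\dil_\lambda$. The Haar measure $dx$ is bi-invariant, and we normalize it so that balls have measure $r^Q$. The abelianization $\ab(x)=(x_1,\dots,x_n)\in\R^n$ is $1$-Lipschitz and preserves the length of Lipschitz curves. It maps the horizontal line $s\mapsto x\exp(s\sum v_\alpha\partial_\alpha)$ to $s\mapsto\ab(x)+sv$. We use two further facts.
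\begin{description}
\item[(G1)] \cite{Pa,CK}. A locally Lipschitz map from an open subset of $G$ to a reflexive Banach space is differentiable a.e.\ with respect to $\ab$, and its differential is its horizontal gradient.
\item[(G2)] \cite{Je}. Let $1\le q<\infty$. If $g$ is Lipschitz on a ball $B$ of radius $r$ and has mean $g_B$, then $\int_B|g-g_B|^q\lesssim_q r^q\int_B|\nabla g|^q$.
\end{description}

\subsection{Uniformly convex targets}
From now on
\[
q=Q-1\ge2,
\]
and $V$ is a Banach space whose modulus of convexity has power type $q$. Hilbert spaces, including $\R$, are examples. Every superreflexive space has an equivalent norm of this kind once $q$ is large enough \cite{Pi}. Such a space is reflexive, and there is a $c>0$ such that every bounded $V$-valued random variable $U$ satisfies
\begin{equation}\label{eq:convex}
c\,\mathbb{E}\|U-\mathbb{E}U\|^q\le\mathbb{E}\|U\|^q-\|\mathbb{E}U\|^q ;
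\end{equation}
see \cite[Sec.~6]{MN}.

\section{A tower of pinched double covers}\label{sec:tower}

\subsection{Levels and blocks}
Fix $\kappa\in\N$ and put $t_k=2^{-\kappa k}$. We call the integers $k\ge1$ \textbf{levels}. Everything that is special about level $k$ will take place inside
\[
H_k=\bigl\{x\in G:\ x_\alpha\in t_k(\Z+\tfrac12)\text{ for some }1\le\alpha\le n\bigr\}.
\]

\begin{lem}[Separation of levels]\label{lem:sep}
For $x\in G$ and $r>0$, at most $n$ levels satisfy both $t_k>4r$ and $\dist(x,H_k)\le r$.
\end{lem}
\begin{proof}
If $j>k$, then $t_k(\Z+\frac12)\subset t_j\Z$, and $t_j\Z$ lies at distance $t_j/2$ from $t_j(\Z+\frac12)$. So each coordinate accounts for at most one such level.
\end{proof}

Every level can be written uniquely as
\[
k=2^{m}(bm+l-1)+2^{m-1},\qquad m\ge1,\quad b\ge0,\quad 1\le l\le m .
\]
The $m$ levels with the same $(m,b)$ form a \textbf{block}. They satisfy $2^mmb<k<2^mm(b+1)$. For these levels put
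\[
R_k=R(m,b)=2^{m+7}\,t_{2^mmb},\qquad \delta_k=t_k\,(t_k/R_k)^{2Q},\qquad \Lambda_m=2^{m+7+\kappa2^mm}.
\]
The ratios $R_k/t_k$ and $t_k/\delta_k$ are powers of $2$, and
\begin{equation}\label{eq:ratios}
256\,m\le R_k/t_k\le\Lambda_m,\qquad \delta_k\ge\Lambda_m^{-2Q-1}R_k .
\end{equation}
Moreover $R(m,0)\ge1$ and $R(m,b)/R(m,b+1)\le\Lambda_m$. Hence blocks of each size occur near every small scale:
\begin{equation}\label{eq:recur}
\text{for all $m\ge 1$ and $\lambda\ge1$ there is a $b$ with $1\le\lambda R(m,b)\le\Lambda_m$.}
\end{equation}

Choose pairs $(\alpha_m,\beta_m)$, with $1\le\alpha_m<\beta_m\le n$, so that every such pair occurs for infinitely many $m$. For the level $k$ with data $(m,b,l)$ define $\xi_k:G\to\C$ and $c_k\in\C$ by
\begin{equation}\label{eq:xi}
\xi_k(x)=\frac{(x_{\alpha_m}-t_k/2)+\ii\,(x_{\beta_m}-t_k/2)}{R_k},\qquad
c_k=\frac14+\frac{2l-1}{4m}+\frac{\ii}{2}.
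\end{equation}
Let $\Gamma\subset\C$ be the grid of points whose real or imaginary part is an integer. Put
\[
S_k=\Gamma\cup(c_k+\Z[\ii]),\qquad Z_k=\xi_k^{-1}(S_k).
\]
The set $Z_k$ is closed and null. Since $R_k/2\in t_k\Z$, it is contained in $H_k$. Moving along horizontal lines shows that $\dist(x,Z_k)=R_k\dist(\xi_k(x),S_k)$.

Let $P_k$ be a maximal $t_k$-separated subset of $H_k$; its points are the \textbf{pinches}. Every point of $G$ is within $3t_k/2$ of $P_k$. The \textbf{amplitude}
\[
a_k(x)=\min\bigl\{\dist(x,Z_k),\ \delta_k+\dist(x,P_k)\bigr\}
\]
is $1$-Lipschitz, vanishes exactly on $Z_k$, and satisfies
\begin{equation}\label{eq:amp}
\dist(x,H_k)\le a_k(x)\le2t_k .
\end{equation}
Finally, define a continuous function $h_k:G\to\C$ by $h_k=0$ on $Z_k$ and
\[
h_k(x)=a_k(x)^2\,\frac{\xi_k(x)-c}{|\xi_k(x)-c|}\qquad(x\notin Z_k),
\]
where $c$ is the point of $c_k+\Z[\ii]$ which lies in the same square of $\C\setminus\Gamma$ as $\xi_k(x)$.

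\subsection{The space}
\begin{defn}[The tower]
Let
\[
X=\bigl\{(x,w)\in G\times\C^{\N}:\ w_k^2=h_k(x)\text{ for all }k\bigr\},
\]
with the distance
\[
d\bigl((x,w),(x',w')\bigr)=\max\bigl\{d_G(x,x'),\ \tfrac12\sup\nolimits_k|w_k-w_k'|\bigr\}.
\]
Put $\pi(x,w)=x$ and $\varphi=\ab\circ\pi$. The group $\{\pm1\}^{\N}$ acts on $X$ by changing the signs of the $w_k$. The action is isometric, and it is transitive on each fibre of $\pi$. Let $\mu_x$ be the invariant probability measure on $\pi^{-1}(x)$, and let $\mu=\int_G\mu_x\,dx$. We write $\tau_k$ for the change of sign of $w_k$ alone.
\end{defn}

Since $|w_k|\le2t_k$, the space $X$ is proper. On a fibre the distance is the ultrametric
\begin{equation}\label{eq:fibre}
d\bigl((x,w),(x,w')\bigr)=\max\{a_k(x):\ w_k\ne w_k'\}.
\end{equation}

\begin{lem}[Lifting]\label{lem:lift}
Let $\gamma:[0,1]\to G$ be $L$-Lipschitz. Every point over $\gamma(0)$ is the starting point of an $L$-Lipschitz curve in $X$ which projects to $\gamma$.
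\end{lem}
\begin{proof}
On each component of $\gamma^{-1}(G\setminus Z_k)$ choose a continuous square root $\sigma_k$ of $h_k\circ\gamma$, and put $\sigma_k=0$ elsewhere. We can prescribe the root $\sigma_k(0)$. Since $a_k\le R_k|\xi_k-c|$, on each component we have
\[
|\sigma_k'|\le L+\frac{a_k\,L}{2R_k|\xi_k-c|}\le2L\quad\text{a.e.}
\]
If $\gamma$ meets $Z_k$ between the times $s$ and $s'$, then $|\sigma_k(s)|+|\sigma_k(s')|\le L|s-s'|$. So $\sigma_k$ is $2L$-Lipschitz, and $(\gamma,(\sigma_k)_k)$ is the required curve.
\end{proof}

\begin{lem}[Measure of balls]\label{lem:balls}
We have $\mu(B(z,r))\approx r^{Q+1/\kappa}$ for $r\le1$, and $\mu(B(z,r))\approx r^Q$ for $r\ge1$. In particular, $\mu$ is doubling.
\end{lem}
\begin{proof}
Let $z=(x,w)$ and $x'\in B(x,r)$. By Lemma~\ref{lem:lift}, the ball $B(z,r)$ contains a point over $x'$. It also contains all points obtained from that one by changing signs at levels with $t_k\le r/2$. Hence
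\[
\mu_{x'}(B(z,r))\ge2^{-\#\{k:\,t_k>r/2\}}\gtrsim\min\{1,r^{1/\kappa}\}.
\]
On the other hand, by Lemma~\ref{lem:sep} and \eqref{eq:amp}, all but at most $n$ of the levels with $t_k>8r$ satisfy $a_k(x')>2r$. At such a level at most one square root of $h_k(x')$ is within $2r$ of $w_k$. Hence $\mu_{x'}(B(z,r))\lesssim\min\{1,r^{1/\kappa}\}$. Now integrate in $x'$.
\end{proof}

\subsection{Limits of rescalings}
For $\lambda\ge1$ and $z\in X$, consider the pointed space $(\lambda X,z)$ together with the $1$-Lipschitz map
\[
y\mapsto\dil_\lambda\bigl(\pi(z)^{-1}\pi(y)\bigr)\in G .
\]
Let $\T$ be the closure of this family under pointed Gromov--Hausdorff convergence of spaces and maps. For $X'\in\T$ we call the limit map $\pi'$, and put $\varphi'=\ab\circ\pi'$. The class $\T$ is compact, because $X$ is doubling. It is stable under changes of base point and under rescalings by factors $\lambda\ge1$. So it contains $X$ and all blow-ups of its members.

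\begin{lem}\label{lem:T}
Every $X'\in\T$ has the following properties.
\begin{description}
\item[(T1)] For $z\in X'$ and $v\in\R^n$ there is a $|v|$-Lipschitz curve $\gamma:[0,1]\to X'$ with $\gamma(0)=z$ and $\varphi'(\gamma(s))=\varphi'(z)+sv$.
\item[(T2)] A Lipschitz curve in $X'$ on which $\varphi'$ is constant is itself constant.
\end{description}
\end{lem}
\begin{proof}
In $X$, property \textbf{(T1)} follows by lifting horizontal lines. It passes to limits by the Arzel\`a--Ascoli Theorem.

A curve as in \textbf{(T2)} lies in a fibre of $\pi'$, since $\ab$ preserves lengths. It is therefore enough to show that these fibres are ultrametric. Suppose that $y_1,y_2,y_3\in X$ have projections within $\eta$ of each other. Move $y_1$ and $y_3$ into the fibre of $y_2$ by Lemma~\ref{lem:lift}. Then \eqref{eq:fibre} gives
\[
d(y_1,y_3)\le\max\{d(y_1,y_2),d(y_2,y_3)\}+3\eta .
\]
This inequality is scale invariant and passes to limits.
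\end{proof}

\section{Differentiability}\label{sec:diff}

\begin{thm}\label{thm:diff}
Every Lipschitz map $f:X\to V$ is differentiable $\mu$-a.e.\ with respect to $\varphi$.
\end{thm}

The statement is local. Throughout this section we therefore assume that $f$ is $1$-Lipschitz and has compact support. The \textbf{jump} of $f$ at level $k$ is
\[
\Delta_kf=f-f\circ\tau_k .
\]
It is $2$-Lipschitz, and $\|\Delta_kf\|\le a_k\circ\pi$. In particular it vanishes over $Z_k$ and has norm at most $\delta_k$ over $P_k$.

\subsection{The candidate differential}
For $j\ge0$ let $f_j$ be the average of $f$ over all changes of sign at levels greater than $j$. The map $f_j$ is $1$-Lipschitz and depends only on $(x,w_1,\dots,w_j)$. By \eqref{eq:amp} and \eqref{eq:fibre},
\begin{equation}\label{eq:approx}
\|f-f_j\|_\infty\le2t_{j+1}.
\end{equation}
Near a point outside $Z_1\cup\dots\cup Z_j$ there are $2^j$ continuous choices of the roots $w_1,\dots,w_j$. We call them sheets. On each sheet $f_j$ is a locally $1$-Lipschitz function of $x$, by Lemma~\ref{lem:lift}. Thus \textbf{(G1)} defines $\nabla f_j$ on the whole fibre over a.e.\ $x$. We regard it as a linear map $\R^n\to V$, of norm at most $1$.

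Differentiating $f_{j-1}=\frac12(f_j+f_j\circ\tau_j)$ shows that $(\nabla f_j)_j$ is a martingale on $(\pi^{-1}(x),\mu_x)$ for a.e.\ $x$. Put
\[
N_j(x)=\sum_{\alpha=1}^n\int\|\partial_\alpha f_j\|^q\,d\mu_x,\qquad e_j=N_j-N_{j-1}\ge0 .
\]
The functions $N_j$ are bounded by $n$ and vanish outside a fixed compact set. Hence
\begin{equation}\label{eq:energy}
\sum_{j\ge1}\int_Ge_j\,dx<\infty .
\end{equation}
Applying \eqref{eq:convex} conditionally on $w_1,\dots,w_{k-1}$ gives, for $1\le k\le j$ and a.e.\ $x$,
\begin{equation}\label{eq:mart}
\sum_{\alpha=1}^n\int\|\partial_\alpha f_j-\partial_\alpha f_{k-1}\|^q\,d\mu_x\lesssim\sum_{i=k}^je_i(x).
\end{equation}
Consequently $\nabla f_j$ converges in $L^q(\mu)$. We denote the limit by $\nabla f$.

\begin{lem}[Transport]\label{lem:transport}
Let $v\in G$ be at distance $|v|$ from the identity. There are measure-preserving maps $T_s:X\to X$, $0\le s\le1$, defined $\mu$-a.e.\ and commuting with every $\tau_k$, with the following properties for a.e.\ $y$. The curve $s\mapsto T_sy$ is $|v|$-Lipschitz, starts at $y$, and ends over $\pi(y)v$. For every linear $D:\R^n\to V$, the map $\tilde f=f-D\circ\varphi$ satisfies
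\[
\|\tilde f(T_1y)-\tilde f(y)\|\le|v|\int_0^1\|\nabla f(T_sy)-D\|\,ds .
\]
\end{lem}
\begin{proof}
Let $\gamma:[0,1]\to G$ be a constant speed geodesic from the identity to $v$. For $x\notin\bigcup_kZ_k$, lift $s\mapsto x\gamma(s)$ as in Lemma~\ref{lem:lift} to a curve $(x\gamma(s),\sigma(x,s))$. To make $\sigma$ Borel, choose on each component the root which equals the principal root at the midpoint of that component. Define
\[
T_s\bigl(x,\epsilon\sigma(x,0)\bigr)=\bigl(x\gamma(s),\epsilon\sigma(x,s)\bigr),\qquad\epsilon\in\{\pm1\}^{\N}.
\]
These maps commute with changes of sign. They preserve $\mu$, because $dx$ is right-invariant.

By Fubini's Theorem, for a.e.\ $y$ and a.e.\ $s$ the point $T_sy$ lies on a sheet of $f_j$, at a point of differentiability. Therefore
\[
f_j(T_1y)-f_j(y)=\int_0^1\nabla f_j(T_sy)\,(\ab\circ\gamma)'(s)\,ds\quad\text{for a.e.\ }y.
\]
Letting $j\to\infty$ in $L^q(\mu)$ gives the same identity for $f$. Now subtract the corresponding identity for $D\circ\varphi$.
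\end{proof}

\subsection{Jumps at the pinches}
The next two lemmas concern the weights
\[
\omega_k(x)=\min\Bigl\{1,\frac{\delta_k}{\dist(x,P_k)}\Bigr\}^{1/2}.
\]
The first is where $q<Q$ and the choice of $\delta_k$ are used. Its constant does not depend on $R_k/t_k$.

\begin{lem}[A Hardy inequality]\label{lem:hardy}
If $g:G\to\R$ is Lipschitz, has compact support and vanishes on $Z_k$, then
\[
\delta_k^{-q}\int_{\{\dist(\cdot,P_k)\le\delta_k\}}|g|^q\,dx\lesssim\int_G\omega_k|\nabla g|^q\,dx .
\]
\end{lem}
\begin{proof}
We drop the index $k$ from $\delta_k,t_k,R_k$.

\step{Step 1: From a pinch to scale $t$.}
Let $p\in P_k$. Put $B_i=B(p,2^i\delta)$ for $0\le i\le I$, where $2^I\delta=t/2$, and let $g_i$ be the mean of $g$ on $B_i$. Since $Q-q=1$, \textbf{(G2)} gives
\begin{gather*}
\delta^{-q}\int_{B_0}|g|^q\lesssim\int_{B_0}|\nabla g|^q+\delta|g_0|^q,\\
\delta\,|g_i-g_{i-1}|^q\lesssim2^{-i}\int_{B_i}|\nabla g|^q .
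\end{gather*}
By H\"older's inequality, $|g_0-g_I|^q\lesssim\sum_{i=1}^I2^{i/4}|g_i-g_{i-1}|^q$. Also $\sum_{i=0}^I2^{-3i/4}\chi_{B_i}\lesssim\omega_k$. Hence
\[
\delta^{-q}\int_{B_0}|g|^q\lesssim\int_{B_I}\omega_k|\nabla g|^q+\delta\,t^{-Q}\int_{B_I}|g|^q .
\]
The balls $B(p,t/2)$, $p\in P_k$, overlap only in null sets. After summing over $p$, it remains to bound $\delta t^{-Q}\int_G|g|^q$.

\step{Step 2: From scale $t$ to scale $R$.}
Along every integral curve of $\partial_{\alpha_m}$, the function $g$ has a zero in each interval of length $R$. The flow of this field preserves $dx$, so $\int_G|g|^q\le R^q\int_G|\nabla g|^q$. Finally, at every point of $G$,
\[
\delta\,t^{-Q}R^q=\frac{\delta}{t}\Bigl(\frac Rt\Bigr)^q\le\Bigl(\frac{\delta}{t}\Bigr)^{1/2}\le2\omega_k .\qedhere
\]
\end{proof}

\begin{lem}[Bounded overlap]\label{lem:overlap}
For $M\ge1$, $i\ge1$ and $x\in G$,
\[
\sum_{k\le i:\ \delta_k\le Mt_i}\omega_k(x)\lesssim M^{1/2}.
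\]
\end{lem}
\begin{proof}
Let $u\ge0$ be an integer. At most $u+3$ levels $k\le i$ have $t_k\le2^{u+2}t_i$. By Lemma~\ref{lem:sep}, at most $n+u+3$ levels $k\le i$ therefore have $\dist(x,P_k)\le2^ut_i$. Grouping the levels by the least such $u$ bounds the sum by
\[
(n+3)+\sum_{u\ge1}(n+u+3)\,(2^{1-u}M)^{1/2}.\qedhere
\]
\end{proof}

\begin{lem}[Jumps are invisible from generic points]\label{lem:jumps}
For $\mu$-a.e.\ $z$, as $r\to0$,
\begin{equation}\label{eq:jumps}
\sup\bigl\{\|\Delta_kf(y)\|:\ y\in B(z,r),\ \pi(y)\in P_k,\ \delta_k\le r\bigr\}=o(r).
\end{equation}
\end{lem}
\begin{proof}
Fix $\eps\in(0,1]$ and put
\[
J_k=\{y\in\pi^{-1}(P_k):\ \|\Delta_kf(y)\|>\eps\delta_k\},\qquad E_k=\bigcup_{y\in J_k}B(y,\delta_k/\eps).
\]

\step{Step 1: The measure of $E_k$.}
Let $j=j(k)$ be the least integer $j\ge k$ with $t_{j+1}\le\eps\delta_k/16$. Then
\begin{equation}\label{eq:range}
\delta_k\le16t_i/\eps\qquad(k\le i\le j(k)).
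\end{equation}
Define
\[
g(x)=\Bigl(\int\|\Delta_kf_j\|^q\,d\mu_x\Bigr)^{1/q}.
\]
This function has compact support and vanishes on $Z_k$. It is $2$-Lipschitz: lifting a geodesic from $x$ to $x'$ and changing signs couples $\mu_x$ with $\mu_{x'}$ at distance $d_G(x,x')$. Away from $Z_1\cup\dots\cup Z_j$, it is locally the normalized $\ell^q$-norm of the values of $\Delta_kf_j$ on the $2^j$ sheets. Since $\Delta_kf_j=\Delta_k(f_j-f_{k-1})$, inequality \eqref{eq:mart} gives
\begin{equation}\label{eq:gradg}
|\nabla g|^q\lesssim\sum_{i=k}^{j(k)}e_i\quad\text{a.e.}
\end{equation}

Take a maximal $\delta_k$-separated subset of $J_k$. The balls of radius $2\delta_k/\eps$ about its points cover $E_k$. The balls of radius $\eps\delta_k/8$ about its points are disjoint and lie over $\{\dist(\cdot,P_k)\le\delta_k\}$. On these smaller balls $\|\Delta_kf\|\ge3\eps\delta_k/4$, and so $\|\Delta_kf_j\|\ge\eps\delta_k/2$ by \eqref{eq:approx}. The doubling property, Lemma~\ref{lem:hardy} and \eqref{eq:gradg} now yield
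\[
\mu(E_k)\lesssim_\eps\delta_k^{-q}\int_{\{\dist(\cdot,P_k)\le\delta_k\}}g^q\,dx\lesssim\sum_{i=k}^{j(k)}\int_G\omega_ke_i\,dx .
\]

\step{Step 2: Summing over the levels.}
By \eqref{eq:range}, Lemma~\ref{lem:overlap} and \eqref{eq:energy},
\[
\sum_k\mu(E_k)\lesssim_\eps\sum_i\int_Ge_i\sum_{k\le i:\ \delta_k\le16t_i/\eps}\omega_k\,dx<\infty .
\]
So a.e.\ $z$ belongs to only finitely many of the sets $E_k$. Fix such a $z$, and let $y$ and $k$ be as in \eqref{eq:jumps}. If $\delta_k\le\eps r$, then $\|\Delta_kf(y)\|\le\eps r$. Otherwise $d(z,y)\le\delta_k/\eps$. For small $r$ the condition $\delta_k\le r$ forces $k$ to be so large that $z\notin E_k$. Then $y\notin J_k$, and again $\|\Delta_kf(y)\|\le\eps r$. To finish, let $\eps$ run through a sequence tending to $0$.
\end{proof}

\subsection{The first-order expansion}
\begin{proof}[Proof of Theorem~\ref{thm:diff}]
Let $z$ be a Lebesgue point of $\nabla f$ at which \eqref{eq:jumps} holds. Put $D=\nabla f(z)$ and $\tilde f=f-D\circ\varphi$. The map $\tilde f$ is $2$-Lipschitz, and $\Delta_k\tilde f=\Delta_kf$. We show that its oscillation on $B(z,r)$ is $o(r)$. All terms $o(r)$ below are uniform in the points and levels involved.

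\step{Step 1: Changing the fibre.}
Let $y\in B(z,3r)$, and let $x'\in G$ satisfy $d_G(\pi(y),x')\le3r$. Let $\tau$ be either the identity or a map $\tau_k$ with $a_k(\pi(y))\le3r$. We claim that there is a point $y'$ over $x'$ such that
\begin{equation}\label{eq:move}
\begin{gathered}
d(y,y')\le d_G(\pi(y),x')+r,\\
\|\tilde f(y)-\tilde f(y')\|+\|\tilde f(\tau y)-\tilde f(\tau y')\|=o(r).
\end{gathered}
\end{equation}
Fix $\theta\in(0,\frac12)$. By left invariance, homogeneity and compactness there is a $\vartheta\in(0,\theta]$, independent of $r$, such that $d_G(uv,u'v)\le\theta r$ whenever $d_G(u,u')\le\vartheta r$ and $|v|\le3r$.

Apply Lemma~\ref{lem:transport} with $v=\pi(y)^{-1}x'$, and put $W=B(y,\vartheta r)$. The maps $T_s$ and $T_s\circ\tau$ preserve $\mu$ and send $W$ into $B(z,10r)$. So the mean over $y_1\in W$ of
\[
\|\tilde f(T_1y_1)-\tilde f(y_1)\|+\|\tilde f(\tau T_1y_1)-\tilde f(\tau y_1)\|
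\]
is at most $6r\,\mu(W)^{-1}\int_{B(z,10r)}\|\nabla f-D\|\,d\mu$. Since $\mu$ is doubling and $z$ is a Lebesgue point, this is less than $\theta r$ for small $r$. Choose $y_1\in W$ at which the sum is less than $\theta r$.

The point $T_1y_1$ lies over a point within $\theta r$ of $x'$. By Lemma~\ref{lem:lift} there is a $y'$ over $x'$ with $d(T_1y_1,y')\le\theta r$. Then $d(y,y')\le|v|+2\theta r$, and the second line of \eqref{eq:move} is at most $9\theta r$. As $\theta$ is arbitrary, the claim follows.

\step{Step 2: Changing one sign.}
Let $y\in B(z,3r)$ and $a_k(\pi(y))\le3r$. By the definition of $a_k$ there is an $x'$ within $3r$ of $\pi(y)$ such that either $x'\in Z_k$, or $x'\in P_k$ and $\delta_k\le3r$. Step 1, with $\tau=\tau_k$, gives a point $y'\in B(z,7r)$ over $x'$. In the first case $\Delta_kf(y')=0$. In the second case $\|\Delta_kf(y')\|=o(r)$, by \eqref{eq:jumps}. In both cases \eqref{eq:move} gives
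\begin{equation}\label{eq:flip}
\|\tilde f(y)-\tilde f(\tau_ky)\|=o(r).
\end{equation}

\step{Step 3: Conclusion.}
Let $y\in B(z,r)$. By Step 1 there is a $y'\in B(z,3r)$ in the fibre of $z$ with $\|\tilde f(y)-\tilde f(y')\|=o(r)$. By \eqref{eq:fibre}, the points $y'$ and $z$ differ only at levels with $a_k(\pi(z))\le3r$.

Fix $\theta\in(0,1)$. By \eqref{eq:amp} and Lemma~\ref{lem:sep}, the number of levels with $\theta r<a_k(\pi(z))\le3r$ is at most $n+1+\log_2(24/\theta)$. Correct the signs of $y'$ at these levels one at a time. The intermediate points stay in $B(z,3r)$, so \eqref{eq:flip} applies to each correction. The last point is within $\theta r$ of $z$. Hence
\[
\|\tilde f(y)-\tilde f(z)\|\le2\theta r+o(r).
\]
Since $\theta$ is arbitrary, $D$ is a differential of $f$ at $z$. It is unique by \textbf{(T1)}.
\end{proof}

\section{Maps from PI-spaces}\label{sec:maps}

\subsection{Monodromy}
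We first show that the branching can be detected by fine chains of points. This form of the statement is the one that survives Gromov--Hausdorff approximation.

\begin{lem}[Parity]\label{lem:parity}
Let $z_0,z_1,\dots,z_N=z_0$ be points of $X$ with
\[
d(z_i,z_{i+1})\le\delta_k/10,\qquad\dist(\pi(z_i),Z_k)\ge\delta_k .
\]
Then the closed polygon with vertices $\xi_k(\pi(z_i))$ has even winding number about each point of $c_k+\Z[\ii]$.
\end{lem}
\begin{proof}
The polygon avoids $S_k$, so it lies in one square of $\C\setminus\Gamma$. We need only consider the point $c\in c_k+\Z[\ii]$ in that square. Let $u_i$ be the coordinate $w_k$ of $z_i$. Then $|u_i|\ge\delta_k$ and $|u_{i+1}-u_i|\le\delta_k/5$. Thus the principal argument $\theta_i$ of $u_{i+1}/u_i$ satisfies $|\theta_i|<\pi/4$. By the definition of $h_k$, the $i$-th edge of the polygon subtends the oriented angle $2\theta_i$ at $c$. Since $u_N=u_0$, we have $\sum_i\theta_i\in2\pi\Z$.
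\end{proof}

\begin{thm}[No doubling quasiconvex space lifts a plane]\label{thm:obstruction}
Let $X'\in\T$, let $Y$ be a nonempty $C$-quasiconvex metric space, and let $F:Y\to X'$ be $L$-Lipschitz, where $C,L\ge1$. Fix $\alpha<\beta$ and put $\zeta=(\varphi'_\alpha+\ii\varphi'_\beta)\circ F$. Assume:
\begin{description}
\item[(Lift)] For all $y\in Y$ and $v\in\C$ there is an $L|v|$-Lipschitz curve $\gamma:[0,1]\to Y$ with $\gamma(0)=y$ and $\zeta(\gamma(s))=\zeta(y)+sv$.
\end{description}
Then $Y$ is not a doubling metric space.
\end{thm}
\begin{proof}
Fix $y_*\in Y$ and an $m\ge2$ with $(\alpha_m,\beta_m)=(\alpha,\beta)$. We will find a rescaling of $Y$ in which $B(y_*,2L)$ contains $m+1$ points at mutual distances greater than $1/(10CL)$. This suffices, since $m$ can be arbitrarily large.

\step{Step 1: Choosing a block.}
Put $\eta=\Lambda_m^{-2Q-1}/20$, so that $\eta\le1/(256m)$. By the definition of $\T$ there are $\lambda\ge1$, $\zeta_0\in\C$ and a map $\iota:B(y_*,3L\Lambda_m)\to X$ such that
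\begin{gather*}
\lambda\,d(\iota y,\iota y')\le L\,d_Y(y,y')+\eta,\\
\bigl|\lambda(\varphi_\alpha+\ii\varphi_\beta)(\iota y)-\zeta(y)-\zeta_0\bigr|\le\eta .
\end{gather*}
By \eqref{eq:recur} we can choose a block $(m,b)$ whose period $R=R(m,b)$ satisfies $1\le\lambda R\le\Lambda_m$.

From now on we use the metric $\tilde d=d_Y/(\lambda R)$ on $Y$, and we put $\xi=(\zeta+\zeta_0)/(\lambda R)$. In this metric $\xi$ is $L$-Lipschitz and satisfies \textbf{(Lift)}, and $\iota$ is defined on $B(y_*,3L)$. By \eqref{eq:ratios} and \eqref{eq:xi}, for every level $k$ of the block,
\begin{equation}\label{eq:iota}
\begin{gathered}
d(\iota y,\iota y')\le R\bigl(L\tilde d(y,y')+\eta\bigr),\qquad 2\eta R\le\delta_k/10,\\
|\xi_k(\pi(\iota y))-\xi(y)|\le\frac1{128m}.
\end{gathered}
\end{equation}
The sets $S_k$ are $\Z[\ii]$-periodic. Translating the construction below by an element of $\Z[\ii]$, we may assume that $\xi(y_*)$ lies in the unit square.

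\step{Step 2: Passing between the branch points.}
Put
\[
p^-=\frac12+\frac{\ii}4,\qquad p^+=\frac12+\frac{3\ii}4,\qquad p_l=\frac14+\frac l{2m}+\frac{\ii}2\quad(0\le l\le m).
\]
The branch point $c_k$ of the $l$-th level of the block is the midpoint of $[p_{l-1},p_l]$. Let $\ell_l$ be the polygonal path from $p^-$ through $p_l$ to $p^+$. It has length less than $1$ and stays at distance at least $1/4$ from $\Gamma$. Its two segments make an angle of at least $\pi/4$ with the horizontal, and $|p_l-c_k|\ge1/(4m)$. Therefore
\begin{equation}\label{eq:clear}
\dist(\ell_l,S_k)\ge\frac1{6m}\quad\text{for every level $k$ of the block.}
\end{equation}
By \textbf{(Lift)} there is a point $y^-\in B(y_*,L)$ with $\xi(y^-)=p^-$. Again by \textbf{(Lift)}, each $\ell_l$ lifts to a curve $\gamma_l$ of length at most $L$ which starts at $y^-$. Let $y_l\in B(y_*,2L)$ be its endpoint. Note that $\xi(y_l)=p^+$.

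\step{Step 3: The endpoints are separated.}
Suppose that $\tilde d(y_l,y_{l'})\le1/(10CL)$ for some $l<l'$. Join these points by a curve of length at most $1/(10L)$. Its image under $\xi$ is a loop in the disc $B(p^+,1/10)$. Together with $\gamma_l$ and the reverse of $\gamma_{l'}$, this curve forms a closed curve $\gamma$ in $B(y_*,3L)$.

Let $k$ be the $(l+1)$-th level of the block, so that $c_k$ lies between $p_l$ and $p_{l'}$. The loop $\xi\circ\gamma$ crosses the horizontal line through $c_k$ only twice: upwards at $p_l$ and downwards at $p_{l'}$. So it has winding number $\pm1$ about $c_k$. It stays at distance at least $1/(6m)$ from $S_k$, by \eqref{eq:clear} and because $\dist(p^+,S_k)\ge1/4$.

Divide $\gamma$ into arcs of diameter at most $\eta/L$. Let $z_0,\dots,z_N=z_0$ be the images under $\iota$ of the division points. By \eqref{eq:iota} we have $d(z_i,z_{i+1})\le\delta_k/10$, and the polygon with vertices $\xi_k(\pi(z_i))$ is uniformly within $1/(64m)$ of $\xi\circ\gamma$. This polygon therefore also has winding number $\pm1$ about $c_k$. Moreover,
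\[
\dist(\pi(z_i),Z_k)\ge\frac{R}{8m}\ge\delta_k .
\]
This contradicts Lemma~\ref{lem:parity}.
\end{proof}

\subsection{The rank of Lipschitz maps}
\begin{thm}\label{thm:rank}
Let $Y$ be a complete differentiability space with a doubling measure. Let $A\subset Y$ be Borel, let $X'\in\T$, and let $F:A\to X'$ be Lipschitz. For $y\in A$ let $\mathcal{W}_y$ be the span of $d(\varphi'_1\circ F)(y),\dots,d(\varphi'_n\circ F)(y)$.
\begin{enumerate}
\item For every Lipschitz $f:X'\to\R$ we have $d(f\circ F)(y)\in\mathcal{W}_y$ for a.e.\ $y\in A$.
\item If $Y$ is quasiconvex, then $\dim\mathcal{W}_y\le1$ for a.e.\ $y\in A$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $(U,\psi)$ be a chart of dimension $N$. Let $y\in A\cap U$ be a density point of $A$ at which \textbf{(Lines)} holds, and at which $f\circ F$ and all the $\varphi'_\alpha\circ F$ are differentiable. Almost every point of $A\cap U$ has these properties.

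\step{Step 1: Blowing up $F$.}
Choose a sequence of rescalings along which $(Y,\psi)$ converges at $y$ to $(Y_\infty,\psi_\infty)$. Since the measure is doubling and $y$ is a density point, the rescalings of $A$ converge to all of $Y_\infty$. Pass to a subsequence along which $(X',\varphi',f)$ converges at $F(y)$ to $(X'',\varphi'',f_\infty)$, where $X''\in\T$, and $F$ converges to a Lipschitz map $F_\infty:Y_\infty\to X''$. Differentiability at $y$ gives
\begin{equation}\label{eq:linear}
f_\infty\circ F_\infty=d(f\circ F)(y)\circ\psi_\infty,\qquad
\varphi''_\alpha\circ F_\infty=d(\varphi'_\alpha\circ F)(y)\circ\psi_\infty .
\end{equation}

\step{Step 2: Proof of (1).}
Let $v\in\R^N$ be annihilated by $\mathcal{W}_y$, and let $\gamma$ be a curve given by \textbf{(Lines)} for $v$. By \eqref{eq:linear}, the map $\varphi''$ is constant on $F_\infty\circ\gamma$. By \textbf{(T2)} this curve is constant. Hence $d(f\circ F)(y)$ annihilates $v$ as well.

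\step{Step 3: Proof of (2).}
Suppose that $d(\varphi'_\alpha\circ F)(y)$ and $d(\varphi'_\beta\circ F)(y)$ are independent. Together they define a surjective linear map $\R^N\to\C$, which has a linear right inverse. By \textbf{(Lines)} and \eqref{eq:linear}, the map $(\varphi''_\alpha+\ii\varphi''_\beta)\circ F_\infty$ then satisfies \textbf{(Lift)} for some $L$. But $Y_\infty$ is doubling and quasiconvex. This contradicts Theorem~\ref{thm:obstruction}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a Carnot group $G$ whose first layer has dimension $n$, and whose homogeneous dimension $Q\ge3$ is so large that $V$ has an equivalent norm with modulus of convexity of power type $Q-1$. A free Carnot group of large step will do. If $V$ is a Hilbert space and $n\ge3$, take $G=\R^n$. Let $X$ be the tower over $G$. By Lemma~\ref{lem:balls} we have $s=Q+1/\kappa$, and $\kappa$ can be as large as we like.

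Property \textbf{(Diff)} is Theorem~\ref{thm:diff}, applied to the targets $\R$ and $V$. Property \textbf{(Rank)} follows from \textbf{(PI)} and Theorem~\ref{thm:rank}, since $\T$ contains $X$ and its blow-ups.

For \textbf{(Blow1)}, let $X'$ be a measured blow-up at a point where \textbf{(Stab)} applies. It is a complete differentiability space with a doubling measure. Apply Theorem~\ref{thm:rank}(1) to the identity of $X'$. It shows that $d\varphi'_1,\dots,d\varphi'_n$ span the cotangent space almost everywhere. By \textbf{(T1)}, the function $\sum_\alpha v_\alpha\varphi'_\alpha$ has pointwise Lipschitz constant $|v|$ at every point. So these differentials are also independent.

For \textbf{(Blow2)}, let $Y$ be a rectifiable path component of a blow-up $X'$, equipped with its length metric. It is $2$-quasiconvex, and the inclusion $Y\to X'$ is $1$-Lipschitz. By \textbf{(T1)} the inclusion satisfies \textbf{(Lift)}. Theorem~\ref{thm:obstruction} shows that $Y$ is not doubling. Since $X'$ is doubling, it is not quasiconvex. By \textbf{(PI)} it is not a PI-space for any measure.
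\end{proof}

\begin{rem}[A compact example]
Let $X_0\subset X$ be the preimage of the unit ball of $G$. It is compact. Lifting geodesics that run towards the identity shows that each ball of $X_0$ of radius $r\le1$ contains a ball of $X$ of radius $r/4$. So $X_0$ is Ahlfors $s$-regular. It satisfies \textbf{(Diff)}, because differentiability is local and the unit sphere of $G$ is null. Lipschitz maps from subsets of PI-spaces into $X_0$ have rank at most one, because $X_0\subset X$.
\end{rem}

\begin{thebibliography}{LLR17}

\bibitem[Bat15]{Ba} D.~Bate, \emph{Structure of measures in Lipschitz differentiability spaces}, J. Amer. Math. Soc. \textbf{28} (2015).

\bibitem[BL17]{BLrect} D.~Bate and S.~Li, \emph{Characterizations of rectifiable metric measure spaces}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{50} (2017).

\bibitem[BL18]{BL} D.~Bate and S.~Li, \emph{Differentiability and Poincar\'e-type inequalities in metric measure spaces}, Adv. Math. \textbf{333} (2018).

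\bibitem[BW25]{BW} D.~Bate and P.~Wald, \emph{Shortcut Laakso spaces, pure PI unrectifiability and differentiability of Lipschitz functions}, arXiv:2510.25715.

\bibitem[Che99]{Ch} J.~Cheeger, \emph{Differentiability of Lipschitz functions on metric measure spaces}, Geom. Funct. Anal. \textbf{9} (1999).

\bibitem[CK09]{CK} J.~Cheeger and B.~Kleiner, \emph{Differentiability of Lipschitz maps from metric measure spaces to Banach spaces with the Radon--Nikod\'ym property}, Geom. Funct. Anal. \textbf{19} (2009).

\bibitem[CKS16]{CKS} J.~Cheeger, B.~Kleiner and A.~Schioppa, \emph{Infinitesimal structure of differentiability spaces, and metric differentiation}, Anal. Geom. Metr. Spaces \textbf{4} (2016); arXiv:1503.07348.

\bibitem[EB19]{EB} S.~Eriksson-Bique, \emph{Characterizing spaces satisfying Poincar\'e inequalities and applications to differentiability}, Geom. Funct. Anal. \textbf{29} (2019).

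\bibitem[HK98]{HK} J.~Heinonen and P.~Koskela, \emph{Quasiconformal maps in metric spaces with controlled geometry}, Acta Math. \textbf{181} (1998).

\bibitem[Jer86]{Je} D.~Jerison, \emph{The Poincar\'e inequality for vector fields satisfying H\"ormander's condition}, Duke Math. J. \textbf{53} (1986).

\bibitem[Kei04]{Ke} S.~Keith, \emph{A differentiable structure for metric measure spaces}, Adv. Math. \textbf{183} (2004).

\bibitem[Laa00]{La} T.~J. Laakso, \emph{Ahlfors $Q$-regular spaces with arbitrary $Q>1$ admitting weak Poincar\'e inequality}, Geom. Funct. Anal. \textbf{10} (2000).

\bibitem[LLR17]{LLR} E.~Le~Donne, S.~Li and T.~Rajala, \emph{Ahlfors-regular distances on the Heisenberg group without biLipschitz pieces}, Proc. Lond. Math. Soc. (3) \textbf{115} (2017).

\bibitem[MN14]{MN} M.~Mendel and A.~Naor, \emph{Nonlinear spectral calculus and super-expanders}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{119} (2014); arXiv:1207.4705.

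\bibitem[Pan89]{Pa} P.~Pansu, \emph{M\'etriques de Carnot--Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un}, Ann. of Math. (2) \textbf{129} (1989).

\bibitem[Pis75]{Pi} G.~Pisier, \emph{Martingales with values in uniformly convex spaces}, Israel J. Math. \textbf{20} (1975).

\bibitem[Sch15]{ScCur} A.~Schioppa, \emph{Examples of $2$-unrectifiable normal currents}, arXiv:1508.00756.

\bibitem[Sch16a]{ScDer} A.~Schioppa, \emph{Derivations and Alberti representations}, Adv. Math. \textbf{293} (2016).

\bibitem[Sch16b]{ScBlow} A.~Schioppa, \emph{The Lip-lip equality is stable under blow-up}, Calc. Var. Partial Differential Equations \textbf{55} (2016).

\bibitem[Sch16c]{ScEx} A.~Schioppa, \emph{An example of a differentiability space which is PI-unrectifiable}, arXiv:1611.01615.

\end{thebibliography}
\end{document}
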